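\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper, total={6in, 9in}]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\SR}{\operatorname{SR}}
\newcommand{\vac}{\mathrm{vac}}
\newcommand{\sv}{\mathsf v}
\newcommand{\se}{\mathsf e}
\newcommand{\so}{\mathsf o}
\newcommand{\si}{\mathsf i}

\title{Multirate Chebyshev filters and the optimal bond dimension\\ of gapped spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The ground state of a gapped chain of $n$ quantum spins can be approximated to accuracy $\varepsilon$ by a matrix product state whose bond dimension $D$ is smaller than any power of $n/\varepsilon$. The best general bound has been $\log D=\widetilde O(\log^{3/4}(n/\varepsilon))$, whereas exactly solvable chains suggest the exponent $1/2$. We show that the optimal exponent is $2/3$. For the upper bound, we regard the interactions far from a cut as a stiff but cheap term and replace the Hamiltonian by the averaged force of a multirate integrator. This removes the stiffness and leaves the ground state unchanged. A Chebyshev filter then yields $\log D=\widetilde O(\Delta^{-1}+\Delta^{-1/3}\log^{2/3}(n/\varepsilon))$ for the spectral gap $\Delta$. An explicit chain shows that both exponents in the second term are sharp. The same results determine the largest R\'enyi entanglement entropy of small order $\alpha$, which is $\alpha^{-2}\Delta^{-1}$ up to logarithms.
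\end{abstract}

\section{Introduction}
We study the ground state of a chain of $n\geq2$ spins of dimension $d$, with Hamiltonian
\begin{equation}\label{eq:H}
H=\sum_{j=1}^{n-1}h_j,\qquad\qquad \|h_j\|\leq1,
\end{equation}
where the Hermitian operator $h_j$ acts on the sites $j$ and $j+1$. We assume that the lowest eigenvalue $E_0$ is simple, with unit eigenvector $\Omega$, and that all other eigenvalues are at least $E_0+\Delta$ for some $0<\Delta\leq1$. For a cut between two neighboring sites, let $\lambda_1\geq\lambda_2\geq\dots$ be the squared Schmidt coefficients of $\Omega$, which we call its \emph{Schmidt weights}, and let $\tau(D)=\sum_{i>D}\lambda_i$. A vector whose Schmidt rank is at most $D$ at every cut is a \emph{matrix product state} (MPS) of bond dimension $D$. The density matrix renormalization group \cite{Whi92} computes with such vectors, so the decay of $\tau(D)$ governs the accuracy it can reach. We ask how large $D$ must be, in the worst case, to approximate $\Omega$ within $\varepsilon$.

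Hastings \cite{Has07} proved that the entanglement entropy of $\Omega$ is bounded independently of $n$ and that a bond dimension polynomial in $n/\varepsilon$ suffices. Arad, Kitaev, Landau and Vazirani \cite{AKLV13}, building on \cite{ALV12}, reduced the entropy bound to order $1/\Delta$ and the bond dimension to
\begin{equation}\label{eq:aklv}
\log D=\widetilde O\big(\Delta^{-1/4}\log^{3/4}n\big)
\end{equation}
for inverse polynomial accuracy and large $n$. Here $\widetilde O$ hides powers of the logarithm of its argument. Huang \cite{Hua14} extended \eqref{eq:aklv} to ground states of bounded degeneracy and bounded the R\'enyi entropy of order $\alpha<1$ by $\widetilde O(\alpha^{-3}\Delta^{-1})$. To our knowledge, the exponents $3/4$ and $3$ have not been improved.

Exactly solvable chains behave much better. Their Schmidt weights are known from corner transfer matrices \cite{PKL99} and decay like $\exp(-c\log^2i)$, a law that Okunishi, Hieida and Akutsu \cite{OHA99} proposed to be universal for homogeneous noncritical chains. It corresponds to the exponent $1/2$ in \eqref{eq:aklv}. The same exponent is a proven upper bound for Gibbs states at fixed temperature \cite{KAA21}. Chains with large entanglement have been constructed in \cite{GoH10,MoS16} and recently in \cite{ABHHT26}, where the entropy is of order $\Delta^{-1/2}$. These constructions concern a closing gap, however, and not the decay of $\tau(D)$ at a fixed gap. The optimal exponent was therefore only known to lie between $1/2$ and $3/4$.

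The exponent $3/4$ is caused by stiffness. The proof of \eqref{eq:aklv} applies a Chebyshev polynomial in $H$, whose degree grows with the square root of the spectral radius. Since the terms far from the cut make that radius proportional to $n$, their spectrum is first truncated. For a frustrated chain the truncation perturbs $\Omega$, and the truncation level must grow linearly in $\log(1/\varepsilon)$. The degree is thus dictated by terms that create no entanglement across the cut.

Abdulle, Grote and Rosilho de Souza \cite{AGR22} removed an analogous bottleneck from stabilized Runge--Kutta methods. When a differential equation contains a cheap and severely stiff term next to an expensive and mildly stiff one, they replace its right-hand side by an \emph{averaged force}, obtained from an auxiliary problem in which the expensive term is frozen. A Chebyshev method for the resulting equation needs a number of stages that depends on the expensive term alone. We carry this idea over to spin chains, with Schmidt rank as the measure of cost. With $u=\log(n/\varepsilon)$, we obtain for the worst-case bond dimension
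\begin{equation}\label{eq:main}
c\,\Delta^{-1/3}u^{2/3}\;\leq\;\log D\;\leq\;C\,\Delta^{-1/3}(u\log u)^{2/3}
\qquad\text{if}\quad C\Delta^{-1}\log^2(2/\Delta)\leq u\leq n.
\end{equation}
The upper bound holds for every $d$. The lower bound holds for $d=64$ and all $\Delta$ below an absolute constant. Throughout, $c$ and $C$ denote positive constants that depend at most on $d$ and may change from line to line.

In Section~\ref{sec:force}, we introduce the averaged force and show that it defines a modified Hamiltonian with the same ground state, a comparable gap and a small spectral radius. In Section~\ref{sec:filter}, we build a Chebyshev filter from it. The Schmidt rank of this filter is estimated in Section~\ref{sec:analysis}, which leads to the upper bound on $\tau(D)$ in Theorem~\ref{thm:tail}. In Section~\ref{sec:model}, we construct a chain that nearly attains this bound and deduce \eqref{eq:main} together with its counterpart for R\'enyi entropies.

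\section{Averaged force and modified Hamiltonian}\label{sec:force}
We first split $H$ into a stiff part, which acts separately on the two ends of the chain, and a mild part supported near the cut. Then we define the averaged force and locate its spectrum.

\subsection{Splitting and averaged force}
Fix a cut and an integer $m\geq1$. We merge all sites to the left of the cut into block $0$, label the next $m$ sites $1,\dots,m$, and merge the remaining ones into block $m+1$. If the chain is too short, we append sites of dimension one. Until the end of Section~\ref{sec:analysis}, $h_j$ denotes the term that couples $j$ and $j+1$ in this labeling, for $j=0,\dots,m$, and \emph{cut $j$} lies between $j$ and $j+1$. The given cut is cut $0$.

Let $F_L$ and $F_R$ be the sums of the terms inside blocks $0$ and $m+1$, each shifted so that its lowest eigenvalue is zero. Then
\begin{equation}\label{eq:split}
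H-E_0=F+S,\qquad F=F_L+F_R\geq0,\qquad S=\sum_{j=0}^mh_j-\kappa,
\end{equation}
where $\kappa$ is the lowest eigenvalue of $F+\sum_jh_j$. Since $F$ has lowest eigenvalue zero, $|\kappa|\leq m+1$ and
\[
\|S\|\leq\rho_S:=2(m+1).
\]
The ground state spans the equilibria of $y'=-Fy-Sy$. In this equation $F$ is arbitrarily stiff, but its flow $e^{-tF}$ is a product operator. All entanglement is created by $S$.

\begin{definition}
For $\eta>0$, the averaged force is $f_\eta(y)=(x_\eta-y)/\eta$, where $x_\eta$ is the result of one implicit Euler step of size $\eta$ for the auxiliary problem
\[
x'=-Fx-Sy,\qquad\qquad x(0)=y.
\]
\end{definition}
Since $x_\eta=(I+\eta F)^{-1}(I-\eta S)y$, we have $f_\eta(y)=-H_\eta y$ with the \emph{modified Hamiltonian}
\[
H_\eta=\Phi\,(H-E_0),\qquad\qquad\Phi=(I+\eta F)^{-1}.
\]
In \cite{AGR22} the auxiliary problem is solved exactly or by an explicit stabilized method. We use an implicit step because the resolvent structure of $\Phi$ is needed in Section~\ref{sec:analysis}.

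\subsection{Spectral analysis of the modified Hamiltonian}
The operator $H_\eta$ is similar to the Hermitian operator $\widehat H_\eta=\Phi^{1/2}(H-E_0)\Phi^{1/2}$. From now on we take $\eta=1/\rho_S$.

\begin{theorem}\label{thm:spec}
Zero is a simple eigenvalue of $\widehat H_\eta$, with eigenvector $\Phi^{-1/2}\Omega$. All other eigenvalues lie in $[\Delta/3,\rho_S]$. Moreover, $\nu:=\langle\Omega,\Phi^{-1}\Omega\rangle\in[1,2]$.
\end{theorem}
\begin{proof}
Clearly $\widehat H_\eta\geq0$ and $\widehat H_\eta\Phi^{-1/2}\Omega=0$. From $F+S\leq F+\rho_S=\rho_S\Phi^{-1}$ we get $\widehat H_\eta\leq\rho_S$. Next,
\[
I\leq\Phi^{-1}=I-\eta S+\eta(H-E_0)\leq2I+\eta(H-E_0),
\]
which gives the bounds on $\nu$. For $y\perp\Omega$ it also gives
\[
\|\Phi^{-1/2}y\|^2\leq\Big(\frac2\Delta+\eta\Big)\langle y,(H-E_0)y\rangle\leq\frac3\Delta\,\langle\Phi^{-1/2}y,\widehat H_\eta\Phi^{-1/2}y\rangle.
\]
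The vectors $\Phi^{-1/2}y$ with $y\perp\Omega$ form a subspace of codimension one. By the min-max principle, the second eigenvalue of $\widehat H_\eta$ is at least $\Delta/3$.
\end{proof}
The spectral radius of $H_\eta$ is thus independent of $F$, and no commutativity of $F$ and $S$ is required. In contrast to a truncation of $F$, the averaging is exact on the ground state: $H_\eta\Omega=0$.

\section{A filter based on the modified Hamiltonian: the multirate Chebyshev filter}\label{sec:filter}
We now approximate the projector $\ket\Omega\bra\Omega$ by means of a polynomial in $H_\eta$. We recall the required properties of Chebyshev polynomials before defining the filter.

\subsection{Chebyshev polynomials}
Let $T_s$ be the Chebyshev polynomial of the first kind of degree $s\geq1$, and set
\begin{equation}\label{eq:p}
\theta=\frac{\eta\Delta}3=\frac{\Delta}{6(m+1)}\leq\frac1{12},\qquad
p(x)=\sum_{k=0}^sp_kx^k=\frac{T_s\big(\frac{2x}{1-\theta}-1\big)}{T_s\big(\frac{2}{1-\theta}-1\big)}.
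\end{equation}
The denominator is at least $T_s(1+2\theta)\geq\frac12(1+2\sqrt\theta)^s\geq\frac12e^{s\sqrt\theta}$, and it is also at least one. All roots of $p$ are positive, so its coefficients alternate in sign and $\sum_k|p_k|=|p(-1)|\leq T_s(4)$. Hence
\begin{equation}\label{eq:pprop}
p(1)=1,\qquad\max_{0\leq x\leq1-\theta}|p(x)|\leq2e^{-s\sqrt\theta},\qquad\sum_{k=0}^s|p_k|\leq8^s.
\end{equation}

\subsection{The multirate Chebyshev filter}
An explicit Euler step of size $\eta$ with the averaged force is given by
\[
M=I-\eta H_\eta=\Phi U,\qquad\qquad U=I-\eta S.
\]
\begin{definition}
The $s$-stage multirate Chebyshev filter is $K_{s,m}=\nu\,p(M)\,\Phi$.
\end{definition}
\begin{lemma}\label{lem:acc}
It holds $\|K_{s,m}-\ket\Omega\bra\Omega\|\leq4e^{-s\sqrt\theta}$.
\end{lemma}
\begin{proof}
We have $p(M)\Phi=\Phi^{1/2}p(I-\eta\widehat H_\eta)\Phi^{1/2}$. By Theorem~\ref{thm:spec} and \eqref{eq:pprop}, the middle factor is within $2e^{-s\sqrt\theta}$ of the orthogonal projector $\nu^{-1}\Phi^{-1/2}\ket\Omega\bra\Omega\Phi^{-1/2}$. The claim follows from $\|\Phi\|\leq1$ and $\nu\leq2$.
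\end{proof}

\subsubsection*{Efficiency of the multirate filter}
By Lemma~\ref{lem:acc}, the accuracy $e^{-u}$ is reached with $s\approx u\sqrt{m/\Delta}$ stages. For a polynomial of degree $s$ in $H$ itself, the logarithm of the Schmidt rank is about $m+s/m$ \cite{AKLV13}. If the same estimate applies to $K_{s,m}$, the best choice of $m$ gives $\Delta^{-1/3}u^{2/3}$. For comparison, truncating $F$ at a level of order $u$ leads to $s\approx u\sqrt{(m+u)/\Delta}$ and thus to \eqref{eq:aklv}. The two counts would agree if truncation at a bounded level were exact, as it is for frustration-free chains.

The difficulty is that $\Phi$ is not a product operator and occurs $s+1$ times in $K_{s,m}$. We show next that only about $s/m$ resolvents have to be paid for.

\section{Rank and convergence analysis}\label{sec:analysis}
We first bound the Schmidt rank of an approximation to $K_{s,m}$ and then deduce the decay of the Schmidt weights of $\Omega$. For an operator $X$, let $\SR(X)$ be the least number of product operators across cut $0$ whose sum is $X$.

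\subsection{Rank analysis}
The following lemma is a form of the classical sinc quadrature \cite{Ste93}, which was used to invert Kronecker sums in \cite{Gra04}. We include its proof in Appendix~\ref{app}.

\begin{lemma}\label{lem:exp}
For $0<\delta\leq1/2$ there are positive numbers $\omega_1,\dots,\omega_q$ and $t_1,\dots,t_q$, with $q\leq2\log^2(40/\delta)+1$, such that
\[
\Big\|A^{-1}-\sum_{k=1}^q\omega_ke^{-t_kA}\Big\|\leq\delta
\]
for every matrix $A=I+P+W$ with $P\geq0$ and $\|W\|\leq1/4$.
\end{lemma}

As in \cite{AKLV13}, we assign each monomial of the filter to a cut that it rarely crosses. The new step is to sum all other terms, together with the factors $\Phi$, into resolvents of Kronecker sums.

\begin{lemma}\label{lem:rank}
There is an operator $X$ with $\|X-p(M)\Phi\|\leq e^{-s}$ and
\[
\log\SR(X)\leq C\Big(m+\Big(\frac sm+1\Big)\log(2sm)\Big).
\]
\end{lemma}
\begin{proof}
Write $U=\sum_{j=0}^mU_j$ with $U_j=(1+\eta\kappa)/(m+1)-\eta h_j$. Then $\|U_j\|\leq2/(m+1)\leq1$, and $U_j$ is a sum of at most $d^2$ products across cut $j$. On the polydisc $|z_0|,\dots,|z_m|\leq1/8$ we have $\|\sum_jz_jU_j\|\leq1/4$, so that
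\[
G(z)=\Big(I+\eta F-\sum_jz_jU_j\Big)^{-1}=\sum_{k\geq0}\Big(\Phi\sum_jz_jU_j\Big)^k\Phi=:\sum_\alpha z^\alpha G_\alpha,
\]
where $\alpha=(\alpha_0,\dots,\alpha_m)$ runs over multi-indices. Therefore
\begin{equation}\label{eq:expand}
p(M)\Phi=\sum_{|\alpha|\leq s}p_{|\alpha|}G_\alpha.
\end{equation}
Let $b=\lfloor s/(m+1)\rfloor$. Every $\alpha$ in \eqref{eq:expand} has an entry $\alpha_j\leq b$. Let $j(\alpha)$ be the smallest such index.

Let $R_j$ be the restriction of $G$ to $z_j=0$. The coefficient of $z_j^a$ in $G$ is $(R_jU_j)^aR_j$. Moreover, $R_j=(A_j^-+A_j^+)^{-1}$, where
\[
A_j^-=I+\eta F_L-\sum_{i<j}z_iU_i,\qquad\qquad A_j^+=\eta F_R-\sum_{i>j}z_iU_i
\]
act on opposite sides of cut $j$. By Lemma~\ref{lem:exp} with $\delta=(700(m+1))^{-s}$, the operator
\[
\widetilde R_j=\sum_{k=1}^q\omega_k\,e^{-t_kA_j^-}\otimes e^{-t_kA_j^+},\qquad\qquad q\leq Cs^2m^2,
\]
is within $\delta$ of $R_j$ on the whole polydisc. For $j=j(\alpha)$ and $a=\alpha_j$, let $\widetilde G_\alpha$ be the coefficient of $\prod_{i\neq j}z_i^{\alpha_i}$ in $(\widetilde R_jU_j)^a\widetilde R_j$. We set $X=\sum_{|\alpha|\leq s}p_{|\alpha|}\widetilde G_\alpha$.

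We first estimate the error. Since $\|R_j\|\leq4/3$ and $\|\widetilde R_j\|\leq2$,
\[
\|(\widetilde R_jU_j)^a\widetilde R_j-(R_jU_j)^aR_j\|\leq(a+1)2^a\delta\leq4^s\delta.
\]
Cauchy's estimate gives $\|\widetilde G_\alpha-G_\alpha\|\leq32^s\delta$. At most $(m+1)^s$ multi-indices have any given length $|\alpha|\leq s$. With \eqref{eq:pprop} we obtain
\[
\|X-p(M)\Phi\|\leq(256(m+1))^s\delta\leq e^{-s}.
\]

To estimate the rank, fix $j$ and $a\leq b$. The function $(\widetilde R_jU_j)^a\widetilde R_j$ is a sum of at most $q^{a+1}d^{2a}$ products
\[
Y(z_0,\dots,z_{j-1})\otimes Z(z_{j+1},\dots,z_m)
\]
across cut $j$. Denote the Taylor coefficients of $Y$ and $Z$ by $Y_{\alpha^-}$ and $Z_{\alpha^+}$. Given $\alpha_j=a$, the condition $j(\alpha)=j$ only requires that all entries of $\alpha^-$ exceed $b$. With $p_k=0$ for $k>s$, the contribution of one product to $X$ is thus
\[
\sum_{k=0}^s\Bigg(\sum_{\substack{|\alpha^-|=k\\ \alpha_i>b\text{ for all }i<j}}Y_{\alpha^-}\Bigg)\otimes\Bigg(\sum_{\alpha^+}p_{k+a+|\alpha^+|}Z_{\alpha^+}\Bigg),
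\]
a sum of $s+1$ products. A product across cut $j$ is a sum of at most $d^{2m}$ products across cut $0$. Summing over $j$ and $a$ yields
\[
\SR(X)\leq(m+1)(b+1)(s+1)\,q^{b+1}d^{2b+2m},
\]
and the claim follows from $b\leq s/m$.
\end{proof}

\begin{theorem}\label{thm:agsp}
For every cut and every $u\geq1$ there is an operator $K$ with $\|K-\ket\Omega\bra\Omega\|\leq e^{-u}$ and
\[
\log\SR(K)\leq B(u):=C\,\Delta^{-1/3}\big(u\log(2u/\Delta)\big)^{2/3}.
\]
\end{theorem}
\begin{proof}
Let $\ell=\log(2u/\Delta)$, $m=\lceil\Delta^{-1/3}(u\ell)^{2/3}\rceil$ and $s=\lceil(u+2)/\sqrt\theta\rceil$. Take $K=\nu X$ with $X$ from Lemma~\ref{lem:rank}. By Lemma~\ref{lem:acc}, the error is at most $4e^{-s\sqrt\theta}+2e^{-s}\leq6e^{-u-2}\leq e^{-u}$. Since $s\leq Cu\sqrt{m/\Delta}$, we have $\log(2sm)\leq C\ell$ and
\[
\log\SR(K)\leq C\Big(m+\frac{u\ell}{\sqrt{m\Delta}}+\ell\Big)\leq C\Delta^{-1/3}(u\ell)^{2/3}.\qedhere
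\]
\end{proof}

\subsection{Convergence analysis}
To approximate $\Omega$, we apply $K$ to a product vector. That some product vector has a large overlap with $\Omega$ follows from a variant of the bootstrapping argument of \cite{ALV12}.

\begin{theorem}\label{thm:tail}
For every cut and every $u\geq1$, it holds $\tau(D)\leq e^{-u}$ as soon as
\begin{equation}\label{eq:tail}
\log D\geq C\,\Delta^{-1}\log^2(2/\Delta)+C\,\Delta^{-1/3}\big(u\log(2u/\Delta)\big)^{2/3}.
\end{equation}
\end{theorem}
\begin{proof}
Let $\mu=\sqrt{\lambda_1}$, let $\phi$ be a unit product vector with $\langle\Omega,\phi\rangle=\mu$, and set $u_0=\log(e/\mu)\geq1$. Take $K$ from Theorem~\ref{thm:agsp} with $u=u_0$. Then $y=K\phi$ has Schmidt rank at most $e^{B(u_0)}$ and $\|y-\mu\Omega\|\leq\mu/e$. No unit product vector has overlap larger than $\mu$ with $\Omega$. The Schmidt decomposition of $y$ therefore gives
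\[
(1-e^{-1})\mu\leq|\langle\Omega,y\rangle|\leq e^{B(u_0)/2}\mu\|y\|\leq e^{B(u_0)/2}(1+e^{-1})\mu^2.
\]
Hence $u_0\leq2+B(u_0)/2$, which implies $u_0\leq C\Delta^{-1}\log^2(2u_0/\Delta)$. It follows that $\log(2u_0/\Delta)\leq C\log(2/\Delta)$ and thus
\[
u_0\leq C\Delta^{-1}\log^2(2/\Delta),\qquad\qquad B(2u_0)\leq C\Delta^{-1}\log^2(2/\Delta).
\]
Now take $K$ with accuracy $e^{-u-u_0}$. Then $\|K\phi/\mu-\Omega\|\leq e^{-u}$, and the logarithm of the Schmidt rank of $K\phi$ is at most $B(u+u_0)\leq B(2u)+B(2u_0)$. We conclude by the Eckart--Young theorem.
\end{proof}
For a fixed gap and large $i$, Theorem~\ref{thm:tail} gives
\begin{equation}\label{eq:decay}
\lambda_i\leq\exp\Big(-c\sqrt\Delta\,\frac{\log^{3/2}i}{\log\log i}\Big),
\end{equation}
whereas \eqref{eq:aklv} corresponds to the power $4/3$ of $\log i$.

\section{Optimality: a model problem}\label{sec:model}
We now construct a chain for which \eqref{eq:decay} is sharp up to the factor $\log\log i$. The following heuristic guides the construction and is not used in the proofs. Suppose that a gapless region can open around the cut at an energy cost $\Delta$, regardless of its size. It then survives for an imaginary time $t$ with weight $e^{-\Delta t}$. During that time, an exclusion process carries $r$ particles across the cut with probability about $e^{-Cr^3/t}$ \cite{DeG09}. The best choice of $t$ gives the weight $e^{-C\sqrt\Delta\,r^{3/2}}$. If each particle carries half of an entangled pair, then $2^r$ Schmidt weights are of this size.

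We borrow the creation of colored pairs from \cite{MoS16} and the local clocks that transport them from space-time circuit Hamiltonians \cite{BrT14}.

\subsection{The model Hamiltonian}
The chain consists of two identical arms, each with sites $1,\dots,L$ numbered away from the central cut. Every site has the eight basis states
\[
\sv\ \text{(vacuum)},\qquad\se\ \text{(empty)},\qquad\so_c\ \text{(outgoing)},\qquad\si_c\ \text{(incoming)},\qquad c\in\{0,1,2\}.
\]
We call $\so_c$ and $\si_c$ \emph{particles} of color $c$. In the conditions below, site $0$ of an arm counts as $\se$ and site $L+1$ as $\sv$. A \emph{move} $x\leftrightarrow y$ of rate $\omega$ stands for the term $\omega(\ket x-\ket y)(\bra x-\bra y)$, multiplied by the projector onto the stated condition. For $0<\gamma\leq1$, the Hamiltonian $H^\gamma$ is the sum of the following terms, where (a)--(e) act on each arm, at all positions and for all colors.
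\begin{enumerate}
\item[(a)] Exchange: $\so_c\si_{c'}\leftrightarrow\si_{c'}\so_c$ on sites $j,j+1$, with rate $1$.
\item[(b)] Reflection: $\so_c\leftrightarrow\si_c$ on site $j$ if site $j+1$ is $\sv$, with rate $1$.
\item[(c)] Growth: $\sv\leftrightarrow\se$ on site $j$ if site $j-1$ is $\se$ and site $j+1$ is $\sv$, with rate $\gamma/2$.
\item[(d)] Filling: $\se\leftrightarrow\so_0$ and $\se\leftrightarrow\si_0$ on site $j$ if site $j-1$ is $\se$ and site $j+1$ is not $\se$, each with rate $\gamma/2$.
\item[(e)] Potential: the energy $2\gamma$ if site $j$ is not $\sv$ and site $j+1$ is $\sv$.
\item[(f)] Emission: $\sum_{c=1}^2\ket{\xi_c}\bra{\xi_c}$ on the two sites next to the cut, where $\xi_c=2^{-1/2}\ket{\si_0\si_0}-\ket{\so_c\so_c}$.
\end{enumerate}
All terms are positive semidefinite and have nonpositive off-diagonal entries. We denote by $\vac$ the configuration in which every site is $\sv$.

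The \emph{queue} of an arm is the list of the colors of its outgoing particles, read away from the cut, followed by the colors of its incoming particles, read towards the cut. Its \emph{message} is the queue with all zeros deleted.

\begin{lemma}\label{lem:gap}
The Hamiltonian $H^\gamma$ has a unique ground state $\psi$ and a gap of at least $\gamma$. It can be chosen with $\psi\geq0$, and then $\psi(\vac)\geq2^{-1/2}$. Moreover, $\psi$ vanishes on every configuration whose two arms have different messages.
\end{lemma}
\begin{proof}
Every configuration other than $\vac$ pays the potential at least once. Hence
\[
H^\gamma\geq2\gamma\,(I-\ket\vac\bra\vac),
\]
and the second eigenvalue is at least $2\gamma$. Only the two growth moves next to the cut act on $\vac$, so $\bra\vac H^\gamma\ket\vac=\gamma$. The lowest eigenvalue thus lies in $[0,\gamma]$, and $2\gamma(1-|\psi(\vac)|^2)\leq\gamma$. Replacing the entries of $\psi$ by their moduli does not increase the energy, so we may take $\psi\geq0$.

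By uniqueness, $\psi$ is supported on the configurations connected to $\vac$ by off-diagonal entries of $H^\gamma$. In these configurations the sites in state $\sv$ form a final segment of each arm. Consequently, (a), (b) and (c) leave the queue unchanged, and (d) inserts or deletes a zero. The term (f) deletes a final zero from both queues and puts the same color in front of both, or does the reverse. The two messages therefore remain equal.
\end{proof}

\subsection{Lower bound for the Schmidt weights}
Fix $1\leq r\leq L$. For $0\leq k\leq r$ and $w\in\{1,2\}^k$, consider the configurations in which both arms have particles on sites $1,\dots,r$, vacuum beyond, and the queue $w0^{r-k}$. Such a configuration is determined by $w$ and the directions $\sigma\in\{\so,\si\}^{2r}$ of the particles, and we denote it by $(\sigma,w)$. Let
\begin{equation}\label{eq:f}
f(\sigma,k)=2^{k/2}\min_{w\in\{1,2\}^k}\psi(\sigma,w).
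\end{equation}
We bound $f$ at level $k=0$ by a minimum principle. To reach level $k=r$, we use a discrete version of Moser's estimate for the logarithm of a supersolution \cite{Mos61}.

Both steps use the following observation. Suppose an arm consists of a run of $\se$, a run of particles and a run of $\sv$, in this order. Then (c) and (d) together contribute at most $2\gamma$ to the diagonal of $H^\gamma$, and (e) at most $2\gamma$. For two such arms,
\begin{equation}\label{eq:diag}
\text{the terms (c), (d), (e) contribute at most $8\gamma$ to the diagonal.}
\end{equation}

\begin{lemma}\label{lem:start}
It holds $f(\sigma,0)\geq\frac\gamma2\,16^{-4r}$ for all $\sigma$.
\end{lemma}
\begin{proof}
Say that an arm has type $(a,b)$ if it consists of $a$ empty sites, then $b$ particles of color $0$, and then vacuum. Let first one arm and then the other run through the types
\[
(0,0),\ (1,0),\ \dots,\ (r,0),\ (r-1,1),\ \dots,\ (0,r).
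\]
This defines classes of configurations $\mathcal C_0=\{\vac\},\mathcal C_1,\dots,\mathcal C_{4r}$. For $l\geq1$, each configuration in $\mathcal C_l$ is linked to one in $\mathcal C_{l-1}$ by a move (c) or (d). Let $\psi_l$ be the minimum of $\psi$ on $\mathcal C_l$, attained at $x$. The moves (a) and (b) preserve $\mathcal C_l$, so their contribution to $(H^\gamma\psi)(x)$ is nonpositive. The term (f) acts only if $l=4r$, and its diagonal is at most one. By \eqref{eq:diag},
\[
0\leq(H^\gamma\psi)(x)\leq\big(8\gamma+[l=4r]\big)\psi_l-\tfrac\gamma2\psi_{l-1},
\]
where $[\,\cdot\,]$ is the indicator of a condition. Thus $\psi_l\geq\psi_{l-1}/16$ for $l<4r$, and $\psi_{4r}\geq\gamma\psi_{4r-1}/18$. The claim follows from $\psi_0\geq2^{-1/2}$.
\end{proof}

\begin{lemma}\label{lem:flow}
There is a $\sigma$ with $f(\sigma,r)\geq f(\sigma,0)\exp(-28\sqrt\gamma\,r^{3/2})$.
\end{lemma}
\begin{proof}
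Let $[\so\so]$ and $[\si\si]$ indicate that the two particles next to the cut are both outgoing or both incoming. We define a directed graph on $V=\{\so,\si\}^{2r}\times\{0,\dots,r\}$ with three kinds of edges. Exchange edges replace $\so\si$ by $\si\so$ on sites $j,j+1$ of one arm. Reflection edges replace $\so$ by $\si$ on site $r$ of one arm. Emission edges replace $\si\si$ by $\so\so$ next to the cut and raise the level $k$ by one. We write $x\sim y$ if $x$ and $y$ are joined by an edge in either direction. The underlying undirected graph is connected.

We first show that, for every $x=(\sigma,k)\in V$,
\begin{equation}\label{eq:super}
0\leq\sum_{y\sim x}\big(f(x)-f(y)\big)+8\gamma f(x).
\end{equation}
Let $w$ attain the minimum in \eqref{eq:f}, and consider $2^{k/2}(H^\gamma\psi)(\sigma,w)\geq0$. The moves (a) and (b) preserve $w$, so each contributes at most $f(x)-f(y)$ for the corresponding neighbor $y$. The term (f) acts in two cases. If $[\si\si]=1$ and $k<r$, it contributes
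\[
f(x)-2^{(k-1)/2}\sum_{c=1}^2\psi(\sigma',cw)\leq f(x)-f(\sigma',k+1).
\]
If $[\so\so]=1$ and $k>0$, we write $w=cw'$, and it contributes
\[
f(x)-2^{(k-1)/2}\psi(\sigma',w')\leq f(x)-f(\sigma',k-1).
\]
In both cases $\sigma'$ is $\sigma$ with the two central directions reversed. The remaining terms contribute at most $8\gamma f(x)$ by \eqref{eq:diag}. This proves \eqref{eq:super}.

By \eqref{eq:super}, if $f$ vanished at one vertex it would vanish at all of them, which Lemma~\ref{lem:start} excludes. So we may set $g=\log f$. We divide \eqref{eq:super} by $f(x)$, sum over $x$ and use $e^t+e^{-t}-2\geq t^2$. This gives
\begin{equation}\label{eq:energy}
\sum_{x\to y}\big(g(x)-g(y)\big)^2\leq8\gamma|V|\leq16\gamma\,r\,4^r.
\end{equation}

Next we define a flow on the edges that start at a level $k<r$. It has the value $1$ on exchange and emission edges and $1/2$ on reflection edges. There are at most $3r^24^r$ such edges. Consider a vertex with $k<r$ and one arm with directions $\sigma_1,\dots,\sigma_r$. The net outflow along the exchange edges of this arm is $[\sigma_1=\so]-[\sigma_r=\so]$, and along its reflection edge it is $[\sigma_r=\so]-1/2$. The two arms together thus give $[\so\so]-[\si\si]$. At any vertex, the emission edges add $[\si\si]$ if $k<r$ and $-[\so\so]$ if $k>0$. The net outflow is therefore $[\so\so]$ at level $0$, $-[\so\so]$ at level $r$, and zero elsewhere.

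Summation by parts, the Cauchy--Schwarz inequality and \eqref{eq:energy} now yield
\[
\sum_\sigma[\so\so]\,\big(g(\sigma,0)-g(\sigma,r)\big)\leq\big(3r^24^r\big)^{1/2}\big(16\gamma\,r\,4^r\big)^{1/2}\leq7\sqrt\gamma\,r^{3/2}4^r.
\]
Exactly $4^{r-1}$ choices of $\sigma$ have $[\so\so]=1$, and the claim follows.
\end{proof}

\begin{theorem}\label{thm:lower}
There are absolute constants $\Delta_0>0$ and $C_1\geq1$ with the following property. For every $0<\Delta\leq\Delta_0$ and every even $L\geq2$, there is a chain \eqref{eq:H} of $L$ sites of dimension $64$, with a unique ground state and a gap of at least $\Delta$, whose Schmidt weights at the central cut satisfy
\[
\lambda_{2^r}\geq\exp\big(-C_1\sqrt\Delta\,r^{3/2}\big)\qquad\text{for all integers $r$ with }1/\Delta\leq r\leq L.
\]
\end{theorem}
\begin{proof}
View $\psi$ as a matrix whose rows and columns are the configurations of the two arms. By Lemma~\ref{lem:gap} it is block diagonal, with one block for each message. Take $\sigma$ from Lemma~\ref{lem:flow}. For each of the $2^r$ messages $w\in\{1,2\}^r$, the block contains the entry $\psi(\sigma,w)\geq2^{-r/2}f(\sigma,r)$, and so has a singular value at least this large. With Lemma~\ref{lem:start} we obtain
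\begin{equation}\label{eq:low}
\lambda_{2^r}\geq\gamma^2\,2^{-33r-2}\exp\big(-56\sqrt\gamma\,r^{3/2}\big).
\end{equation}
Every term of $H^\gamma$ acts on at most three consecutive sites. After merging the sites of each arm in pairs, $H^\gamma$ is a nearest-neighbor Hamiltonian on $L$ sites of dimension $64$. Its interactions are bounded by an absolute constant $C_0\geq1$. We take $\Delta_0=1/C_0$, $\gamma=C_0\Delta$ and $H=H^\gamma/C_0$. For $r\geq1/\Delta$ we have $\gamma^2\geq e^{-2r}$ and $r\leq\sqrt\Delta\,r^{3/2}$, so \eqref{eq:low} gives the claim.
\end{proof}
Apart from the two ends, the interactions of this chain do not depend on $L$ or $r$. A single model thus attains the power $3/2$ in \eqref{eq:decay} at all scales.

\subsection{Bond dimension and R\'enyi entropies}
Let $D(n,\Delta,\varepsilon)$ be the least $D$ such that the ground state of every chain \eqref{eq:H} with $n$ sites and a gap of at least $\Delta$ is within distance $\varepsilon$ of an MPS of bond dimension $D$.

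\begin{theorem}\label{thm:mps}
Let $0<\varepsilon\leq1/2$ and $u=\log(n/\varepsilon)$. Then
\[
\log D(n,\Delta,\varepsilon)\leq C\,\Delta^{-1}\log^2(2/\Delta)+C\,\Delta^{-1/3}\big(u\log(2u/\Delta)\big)^{2/3}.
\]
If $d=64$, $\Delta\leq\Delta_0$ and $C/\Delta\leq u\leq n$, then
\[
\log D(n,\Delta,\varepsilon)\geq c\,\Delta^{-1/3}u^{2/3}.
\]
\end{theorem}
\begin{proof}
By \cite[Lemma 1]{VeC06}, for every $D$ there is an MPS $\phi$ of bond dimension $D$ such that $\|\Omega-\phi\|^2$ is at most twice the sum of $\tau(D)$ over all cuts. The upper bound follows from Theorem~\ref{thm:tail} with $\log(2n/\varepsilon^2)\leq2u$ in place of $u$.

For the lower bound, let $r$ be the largest even integer with $C_1\sqrt\Delta\,r^{3/2}\leq u/2$. If $u\geq C/\Delta$ with $C$ large enough, then $u\geq5$, $r\geq1/\Delta$ and $r\geq c\Delta^{-1/3}u^{2/3}$. Also $r\leq\sqrt\Delta\,r^{3/2}\leq u\leq n$. Place $k=\lfloor n/r\rfloor\geq n/(2u)$ decoupled copies of the chain of Theorem~\ref{thm:lower}, with $L=r$, side by side. Pin each remaining site to a fixed state by an on-site term with gap $\Delta$. The resulting chain has a gap of at least $\Delta$, and $\Omega$ is the product of $\psi^{\otimes k}$ and the pinned states.

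Let $\phi$ be a unit MPS of bond dimension $D<2^r$. Expand $\phi=\sum_b\phi_b\otimes\ket b$ in an orthonormal basis of the sites outside the first copy. Each $\phi_b$ has Schmidt rank at most $D$ at the central cut of that copy, so
\[
|\langle\psi,\phi_b\rangle|^2\leq(1-\lambda_{2^r})\|\phi_b\|^2\leq(1-e^{-u/2})\|\phi_b\|^2.
\]
Hence $\sum_b\langle\psi,\phi_b\rangle\ket b$ has squared norm at most $1-e^{-u/2}$, and it is again an MPS of bond dimension $D$. By induction, $|\langle\Omega,\phi\rangle|^2\leq\exp(-ke^{-u/2})$. Since
\[
ke^{-u/2}\geq\frac{\varepsilon\,e^{u/2}}{2u}\geq\varepsilon\geq2\varepsilon^2,
\]
we get $|\langle\Omega,\phi\rangle|^2<1-\varepsilon^2$. No multiple of $\phi$ is therefore within $\varepsilon$ of $\Omega$, and $D(n,\Delta,\varepsilon)\geq2^r$.
\end{proof}
For $u\geq C\Delta^{-1}\log^2(2/\Delta)$, the second term of the upper bound absorbs the first and $\log(2u/\Delta)\leq C\log u$. This proves \eqref{eq:main}. We finally turn to the R\'enyi entropies $S_\alpha=(1-\alpha)^{-1}\log\sum_i\lambda_i^\alpha$.

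\begin{theorem}\label{thm:renyi}
For $0<\alpha\leq1/2$, every cut of every chain \eqref{eq:H} satisfies
\[
S_\alpha\leq C\,\alpha^{-2}\Delta^{-1}\log^2\frac2{\alpha\Delta}.
\]
If $\alpha\leq1/(4C_1)$ and $L\geq\alpha^{-2}\Delta^{-1}$, the central cut of the chain of Theorem~\ref{thm:lower} satisfies $S_\alpha\geq c\,\alpha^{-2}\Delta^{-1}$.
\end{theorem}
\begin{proof}
Let $D_u$ be the least integer satisfying \eqref{eq:tail}, and let $\ell=\log(2/(\alpha\Delta))$. For integers $u\geq1$, all weights with $i>D_u$ are at most $e^{-u}$. Hence
\[
\sum_i\lambda_i^\alpha\leq D_1+\sum_{u\geq1}D_{u+1}e^{-\alpha u}.
\]
The second term in \eqref{eq:tail} is at most $\alpha u/2$ once $u\geq C\alpha^{-3}\Delta^{-1}\ell^2$, and below this threshold it is at most $C\alpha^{-2}\Delta^{-1}\ell^2$. Thus $\log D_u\leq\alpha u/2+C\alpha^{-2}\Delta^{-1}\ell^2$ for all $u\geq1$. Summing the geometric series gives the upper bound.

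For the lower bound take $r=\lceil(4C_1\alpha)^{-2}\Delta^{-1}\rceil$. Then $1/\Delta\leq r\leq L$ and $C_1\alpha\sqrt{\Delta r}\leq1/2$, so Theorem~\ref{thm:lower} yields
\[
S_\alpha\geq\log\big(2^r\lambda_{2^r}^\alpha\big)\geq r\,(\log2-1/2).\qedhere
\]
\end{proof}

\section{Conclusion}
We have treated the interactions far from a cut as the stiff but cheap part of a multirate problem. The averaged force of \cite{AGR22} then yields a modified Hamiltonian that keeps the ground state exactly and whose spectral radius depends only on a window next to the cut (Theorem~\ref{thm:spec}). The Chebyshev filter built on it lowers the exponent in the bond dimension of gapped ground states from $3/4$ to $2/3$. The model of Section~\ref{sec:model} shows that this exponent, and the accompanying factor $\Delta^{-1/3}$, cannot be improved (Theorem~\ref{thm:mps}). In particular, a spectral gap alone does not imply the decay $\exp(-c\log^2i)$ found in solvable chains.

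The two bounds in \eqref{eq:main} still differ by a factor $(\log u)^{2/3}$. Moreover, our model is translation invariant on each arm but has a defect at the cut. Whether the exponent $1/2$ holds for fully translation-invariant gapped chains is not decided here.

\appendix
\section{Proof of the quadrature lemma}\label{app}
\begin{proof}[Proof of Lemma~\ref{lem:exp}]
For $|\arg t|\leq\pi/3$ and any unit vector $y$,
\[
\operatorname{Re}\langle y,tAy\rangle\geq\operatorname{Re}t-|t|/4\geq|t|/4,
\]
so that $\|e^{-tA}\|\leq e^{-|t|/4}$. The entire function $\Psi(x)=e^x\exp(-e^xA)$ thus satisfies $\int_{\mathbb R}\Psi(x)\,dx=A^{-1}$ and
\[
\|\Psi(x+iv)\|\leq e^x\exp(-e^x/4)\leq9e^{-|x|}\qquad\text{for }x\in\mathbb R,\ |v|\leq\pi/3.
\]
The middle expression has integral $4$. Shifting the contour to $v=\pm1$ shows that $\widehat\Psi(\xi)=\int_{\mathbb R}\Psi(x)e^{-i\xi x}dx$ satisfies $\|\widehat\Psi(\xi)\|\leq4e^{-|\xi|}$.

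Let $\Lambda=\log(40/\delta)\geq1$ and $h=1/\Lambda$. By the Poisson summation formula,
\[
\Big\|h\sum_{k\in\mathbb Z}\Psi(kh)-A^{-1}\Big\|\leq8\sum_{l\geq1}e^{-2\pi l\Lambda}\leq9e^{-\Lambda}.
\]
The terms with $|kh|>\Lambda$ contribute at most $18he^{-\Lambda}/(1-e^{-h})\leq29e^{-\Lambda}$. After dropping them, at most $2\Lambda^2+1$ terms remain, and the error is at most $38e^{-\Lambda}\leq\delta$. The nodes $e^{kh}$ and the weights $he^{kh}$ depend only on $\delta$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGR22} A.~Abdulle, M.~J. Grote, and G.~Rosilho de Souza. Explicit stabilized multirate method for stiff differential equations. \emph{Math. Comp.}, 91:2681--2714, 2022. arXiv:2006.00744.

\bibitem{ABHHT26} A.~Anshu, S.~Balasubramanian, J.~Haferkamp, A.~W. Harrow, and X.~Tan. Depth-1 expanders on the unitary group and applications. arXiv:2609.01605, 2026.

\bibitem{AKLV13} I.~Arad, A.~Kitaev, Z.~Landau, and U.~Vazirani. An area law and sub-exponential algorithm for 1D systems. arXiv:1301.1162, 2013.

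\bibitem{ALV12} I.~Arad, Z.~Landau, and U.~Vazirani. Improved one-dimensional area law for frustration-free systems. \emph{Phys. Rev. B}, 85:195145, 2012.

\bibitem{BrT14} N.~P. Breuckmann and B.~M. Terhal. Space-time circuit-to-Hamiltonian construction and its applications. \emph{J. Phys. A}, 47:195304, 2014.

\bibitem{DeG09} B.~Derrida and A.~Gerschenfeld. Current fluctuations of the one dimensional symmetric simple exclusion process with step initial condition. \emph{J. Stat. Phys.}, 136:1--15, 2009.

\bibitem{GoH10} D.~Gottesman and M.~B. Hastings. Entanglement versus gap for one-dimensional spin systems. \emph{New J. Phys.}, 12:025002, 2010.

\bibitem{Gra04} L.~Grasedyck. Existence and computation of low Kronecker-rank approximations for large linear systems of tensor product structure. \emph{Computing}, 72:247--265, 2004.

\bibitem{Has07} M.~B. Hastings. An area law for one-dimensional quantum systems. \emph{J. Stat. Mech.}, P08024, 2007.

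\bibitem{Hua14} Y.~Huang. Area law in one dimension: degenerate ground states and Renyi entanglement entropy. arXiv:1403.0327, 2014.

\bibitem{KAA21} T.~Kuwahara, \'A.~M. Alhambra, and A.~Anshu. Improved thermal area law and quasilinear time algorithm for quantum Gibbs states. \emph{Phys. Rev. X}, 11:011047, 2021.

\bibitem{Mos61} J.~Moser. On Harnack's theorem for elliptic differential equations. \emph{Comm. Pure Appl. Math.}, 14:577--591, 1961.

\bibitem{MoS16} R.~Movassagh and P.~W. Shor. Supercritical entanglement in local systems: counterexample to the area law for quantum matter. \emph{Proc. Natl. Acad. Sci. USA}, 113:13278--13282, 2016.

\bibitem{OHA99} K.~Okunishi, Y.~Hieida, and Y.~Akutsu. Universal asymptotic eigenvalue distribution of density matrices and corner transfer matrices in the thermodynamic limit. \emph{Phys. Rev. E}, 59:R6227, 1999.

\bibitem{PKL99} I.~Peschel, M.~Kaulke, and \"O.~Legeza. Density-matrix spectra for integrable models. \emph{Ann. Phys. (Leipzig)}, 8:153--164, 1999.

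\bibitem{Ste93} F.~Stenger. \emph{Numerical Methods Based on Sinc and Analytic Functions}. Springer, New York, 1993.

\bibitem{VeC06} F.~Verstraete and J.~I. Cirac. Matrix product states represent ground states faithfully. \emph{Phys. Rev. B}, 73:094423, 2006.

\bibitem{Whi92} S.~R. White. Density matrix formulation for quantum renormalization groups. \emph{Phys. Rev. Lett.}, 69:2863--2866, 1992.
\end{thebibliography}

\end{document}
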